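\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\KG}{\mathrm{KG}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\I}{\mathcal I}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\shr}{shr}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\enspace}
\title{Local Colorings of Generalized Kneser Graphs\\and a Sparse Borsuk--Ulam Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
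\begin{document}
\maketitle

\begin{abstract}
We consider balanced divisions of indivisible goods between two groups of
agents with monotone valuations, with no limit on the number of agents.
We prove that envy-freeness up to $c$ goods can be impossible only if
$\Omega(c^2)$ different agents raise objections within $c$ swaps of a single
allocation. This order is optimal.

The result follows from a bound on the local chromatic number of the
generalized Kneser graph $\KG(2n,n,r)$. Every proper coloring, however many
colors it uses, has a vertex with $\Omega(r^2)$ colors in its neighborhood.
For $n\ge4r^2$ this matches the Hadamard coloring up to a constant factor.
The box-complex bounds for these graphs are only linear in $r$.

The main theorem is a Borsuk--Ulam theorem for sparse maps on the discrete
cube. If a family of odd $1$-Lipschitz functions has at most $t$ nonzero
members at each vertex, then at some vertex all members are $O(\sqrt t)$.
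Neither the size of the family nor the dimension enters the bound.
The proof rounds a fractional point by means of a kernel vector of a finite
Dirac matrix, whose existence comes from $K$-theory. We also obtain a
quadratic Lebesgue covering theorem for $\ell_1$ lattices, and discrepancy
$O(\sqrt m\log(2q/m))$ for $q\ge m$ nonadditive functions of $m$ items.
\end{abstract}

\section{Introduction}\label{sec:intro}

Two groups of agents are to divide $2n$ indivisible goods, with $n$ goods
for each group. Each agent evaluates bundles by her own monotone valuation.
Given an allowance $c$, she \emph{rejects} an allocation if she prefers the
other group's bundle even after any $c$ or fewer goods are taken out of it.
An allocation that nobody rejects is \emph{envy-free up to $c$ goods}, or
EF$c$. The known guarantees for this problem limit the total number of
agents. Our first result shows that only the number who are involved
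near one allocation matters. A \emph{swap} exchanges one good from each
bundle. An agent \emph{objects near} a balanced allocation if she rejects
some allocation reachable from it by at most $c$ swaps.

\begin{theorem}[A local condition for balanced EF$c$]\label{thm:fair}
Suppose that at most $t$ agents object near each balanced allocation.
If $c\ge2500\sqrt t$, then a balanced EF$c$ allocation exists, whatever
the numbers of agents and goods. The order $\sqrt t$ is optimal.
\end{theorem}

Kyropoulou, Suksompong, and Voudouris \cite{KSV} connected this allocation
problem with generalized Kneser graphs. Alipour and Jafari \cite{AJ}
used the connection to settle the case $c=1$. For $q$ agents in total they
obtained balanced EF$c$ with $c=O(\sqrt{q\log q})$, from the nonadditive
discrepancy bound of Hollender, Manurangsi, Meka, and Suksompong \cite{HMMS}
and Dupr\'e la Tour and Fujii \cite{DF}. That argument spends one
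topological dimension and one term of a union bound on every agent.
Theorem~\ref{thm:fair} removes both dependences on $q$.

\paragraph{The chromatic result.}
Write $G_{n,r}=\KG(2n,n,r)$ for the graph on the $n$-subsets of a $2n$-set
in which two sets are adjacent if they share fewer than $r$ elements.
The \emph{local chromatic number} $\psi(G)$ is the least $k$ such that some
proper coloring of $G$ has at most $k$ colors in every closed neighborhood.
It was introduced by Erd\H{o}s, F\"uredi, Hajnal, Komj\'ath, R\"odl, and
Seress \cite{EFH}. They showed that $\psi(G)=3$ is compatible with an
arbitrarily large chromatic number $\chi(G)$, although always
$\psi(G)\le\chi(G)$.

\begin{theorem}\label{thm:local}
For all $n\ge r\ge1$,
\[
                    \psi(G_{n,r})>(r/2500)^2 .
\]
Consequently $\psi(G_{n,r})=\Theta(r^2)$, uniformly for $n\ge4r^2$.
\end{theorem}

The upper bound is the Hadamard coloring of Balogh, Cherkashin, and Kiselev
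\cite{BCK}, which gives $\chi(G_{n,r})\le16r^2$ for $n\ge4r^2$.
They proved a quadratic lower bound for colorings by Frankl families.
For arbitrary colorings, $\chi(G_{n,r})=\Omega(r^2/\log r)$ was proved in
\cite{AJ}. Neither statement bounds $\psi$. The topological bound of
Simonyi and Tardos \cite{ST} does apply to $\psi$, but it cannot exceed a
linear function of $r$ here: the box complex of $G_{n,r}$ has index at most
$4r-5$ when $r\ge2$ and $n\ge2r-1$ \cite[Theorem~1.3]{AJ}.

\paragraph{Sparse maps on the cube.}
A function $f:\{\pm1\}^m\to\R$ is \emph{odd} if $f(-x)=-f(x)$, and
\emph{$1$-Lipschitz} if changing one coordinate changes its value by at most
one. Both results above come from the following theorem.

\begin{theorem}[Sparse Borsuk--Ulam theorem]\label{thm:sparse}
Let $f_1,\ldots,f_q$ be odd $1$-Lipschitz functions on $\{\pm1\}^m$.
Suppose that at most $t$ of them are nonzero at each vertex. Then some
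vertex $x$ satisfies
\[
                    \max_i|f_i(x)|\le850\sqrt t .
\]
\end{theorem}

The set of nonzero functions may vary from vertex to vertex, and every
function may depend on every coordinate. In an equivalent form,
\emph{every} family of odd $1$-Lipschitz functions has a vertex where its
$t+1$ largest absolute values agree to within $O(\sqrt t)$
(Corollary~\ref{cor:tie}). Even for linear functions, this is not a direct
consequence of Spencer's theorem \cite{Spencer}. A rounding that controls
the functions currently largest may allow others to overtake them.

The case $t=q$ has no sparsity hypothesis. It gives the nonadditive bound
asked for in \cite{HMMS}, and the quadratic lower bound in the cube
coloring problem of Alon and Long; see \cite[Section~2.6]{Ellis}.

\paragraph{Rounding by a kernel vector.}
Independent rounding compares a vertex with the expected values of the
functions. We instead let the target value $y\in\R^q$ be a parameter.
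To a fractional point and a target we attach a Hermitian matrix, depending
also on a point of a polydisc. Its terms are multiplied by anticommuting
Clifford generators. A kernel vector defines a probability distribution on
the neighboring lattice points.

Anticommutation allows each function to be tested separately. The test shows
that it stays within $O(\sqrt t)$ of its target, apart from a tail
proportional to the probability that it is nonzero. These probabilities
sum to at most $t$. A second test, applied to each coordinate direction,
excludes kernel vectors on the boundary of the polydisc. The family of
matrices therefore defines a class in $K$-theory. We identify it with a
Thom class, and this forces a kernel vector whose target is near zero.

\paragraph{Many functions and few items.}
Random truncation turns an arbitrary family into a sparse one.

\begin{theorem}\label{thm:many}
For any $q\ge m$ odd $1$-Lipschitz functions on $\{\pm1\}^m$, some vertex
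satisfies
\[
              \max_i|f_i(x)|\le6800\sqrt m\,\log_2(2q/m).
\]
Consequently $\chi(G_{n,r})\ge\frac n2\,2^{\,r/(13600\sqrt n)}$ whenever
$13600\sqrt n<r\le n$.
\end{theorem}

The chromatic bound exceeds the fractional chromatic number in the range
$\sqrt n\ll r\ll\sqrt{n\log n}$. It falls short of the bound
$ne^{\Omega(r^2/n)}$ known for colorings by Frankl families \cite{BCK},
because Spencer's additive estimate has the square root of our logarithm.

\paragraph{Covering the lattice.}
The same proof gives a discrete form of Lebesgue's covering theorem.

\begin{theorem}\label{thm:lebesgue}
Let $r\ge1$. For every partition of $\Z^N$ into sets of uniformly bounded
diameter, some $\ell_1$ ball of radius $r$ meets at least
$\min\{N/2,(r/1700)^2\}$ parts.
\end{theorem}

The classical theorem gives a number of parts linear in $r$, for $r\le N$.
A partition into large bricks has at most $N+1$ parts in every such ball.
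Thus radius $O(\sqrt N)$ already forces the largest possible order.

\paragraph{Related perspectives.}
Wang, Xie, and Yu \cite{WXY} proved Gromov's cube inequality with a Dirac
operator having one confining potential for each pair of opposite faces.
Our potentials follow that idea. The square-root bound for a sum of
anticommuting cube directions is familiar from Huang's sensitivity theorem
\cite{Huang}. Our matrices resemble the spectral localizers of Loring and
Schulz-Baldes \cite{LS}, and the disc parameters play the role of the
auxiliary dimension in Kaplan's lattice fermions \cite{Kaplan}. A smallness
condition imposed on one direction at a time also appears in the proof of
the Koml\'os conjecture by Guo, Fang, and Lu \cite{GFL}. Covering questions
for $\ell_1$ lattices are raised in \cite{DS}, and neighborhood versions of
Lebesgue's theorem in the $\ell_\infty$ norm are proved in \cite{VW}.

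\paragraph{Open problems.}
Can $\log(2q/m)$ be replaced by its square root in Theorem~\ref{thm:many}?
Is $\psi(G_{n,r})=\chi(G_{n,r})$? Our constants are not optimized, and they
give no information about the exact value of $\chi(G_{n,3})$ asked for
in \cite{AJ}.

\paragraph{Reading the paper.}
Sections~\ref{sec:fair} and~\ref{sec:quadratic} reduce
Theorems~\ref{thm:fair}--\ref{thm:sparse} and~\ref{thm:lebesgue} to one
statement about the boundary of a lattice box. Section~\ref{sec:many} deduces
Theorem~\ref{thm:many}. Section~\ref{sec:topology} constructs the matrices
and gives the topological argument. Section~\ref{sec:kernel} proves the
estimates on kernel vectors.

\section{Balanced fair division and local colorings}\label{sec:fair}

If every allocation is rejected, the names of the rejecting agents form a
proper coloring. Under this correspondence, the allocations within $c$ swaps
of a given one form the neighborhood of a vertex.
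Table~\ref{tab:fair} lists the resulting guarantees.

\begin{table}[ht]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
Source & Hypothesis & Allowance $c$\\
\midrule
\cite{AJ} & five agents; nine agents & $1$; $2$\\
\cite{AJ}, using \cite{HMMS,DF} & $q$ agents & $O(\sqrt{q\log q})$\\
Theorem~\ref{thm:fair} & $t$ agents object near each allocation & $O(\sqrt t)$, optimal\\
Theorem~\ref{thm:many} & $q\ge n$ agents, $2n$ goods & $O(\sqrt n\log(2q/n))$\\
\bottomrule
\end{tabular}
\caption{Balanced EF$c$ for two prescribed groups with monotone valuations.}
\label{tab:fair}
\end{table}

Identify a balanced allocation with the $n$-set $A$ given to the first
group. An agent with valuation $u$ and bundle $P\in\{A,A^c\}$ rejects it when
$u(P)<u(P^c\setminus T)$ for every $T\subseteq P^c$ with $|T|\le c$.
The next lemma is from \cite{KSV} and \cite[Lemma~2.2]{AJ}.

\begin{lemma}\label{lem:reject}
For $n>c$, no agent rejects two adjacent vertices of $G_{n,c+1}$.
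\end{lemma}
\begin{proof}
Let $P,P'$ be her bundles in two adjacent allocations. They are $n$-sets,
so $|P^c\cap P'^c|=|P\cap P'|\le c$. Rejection of the first gives
$u(P)<u(P^c\cap P')\le u(P')$. Rejection of the second would give
$u(P')<u(P)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fair}]
If $n\le c$, every balanced allocation is EF$c$. Suppose that $n>c$ and
that every balanced allocation is rejected. Color each by one rejecting
agent. By Lemma~\ref{lem:reject} this is a proper coloring of $G_{n,c+1}$.
The neighbors of $A$ are exactly the allocations within $c$ swaps of $A^c$,
so they carry at most $t$ colors. Proposition~\ref{prop:neighbors} below
gives $c+1<2500\sqrt t$, contrary to the hypothesis.

For optimality, let $n\ge4(c+1)^2$. Then $\chi(G_{n,c+1})\le16(c+1)^2$.
Whenever two nonempty groups have at least $\chi(G_{n,c+1})$ members in
total, some monotone valuations admit no balanced EF$c$ allocation
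\cite[Theorem~2.1]{AJ}. Hence the conclusion can fail with $t=16(c+1)^2$.
\end{proof}

The same coloring, together with the chromatic bound in
Theorem~\ref{thm:many}, gives the last row of the table.

\section{The quadratic lower bound}\label{sec:quadratic}

There are two reductions. A coloring with few colors in each neighborhood
gives a sparse map on the cube. A sparse map on the cube gives one on the
boundary of a box whose dimension depends only on the sparsity.

\subsection{The statement on a box}
For positive integers $d,L$, put
\[
             \Sigma=\Sigma_{d,L}=\{x\in\Z^{d+1}:\|x\|_\infty=L\}.
\]
Two lattice points are \emph{adjacent} if their $\ell_1$ distance is one.
Call a map $F:\Sigma\to\R^q$ \emph{admissible} if
\begin{enumerate}[(i)]
\item $F(-x)=-F(x)$ for all $x\in\Sigma$;
\item $\|F(x)-F(x')\|_\infty\le1$ for adjacent $x,x'\in\Sigma$;
\item every $F(x)$ has at most $d$ nonzero coordinates.
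\end{enumerate}

\begin{theorem}[The box theorem]\label{thm:box}
Let $d\ge2$ be even. Every admissible map on $\Sigma_{d,L}$ has a point $x$
with $\|F(x)\|_\infty\le600\sqrt d$.
\end{theorem}

Its proof occupies Sections~\ref{sec:topology} and~\ref{sec:kernel}.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
We may assume that $t$ is a positive integer. Take $d=2t$ and $L=m$.
Define $\pi:\Sigma\to\{\pm1\}^m$ by $\pi(x)_k=\sgn x_j$, where $j$ is the
least index with $|x_j|\ge k$. Such an index exists because
$\|x\|_\infty=m$, and clearly $\pi(-x)=-\pi(x)$. Between adjacent points,
one number $|x_j|$ changes between $k-1$ and $k$, and only $\pi(x)_k$ can
change. Thus $(f_1,\ldots,f_q)\circ\pi$ is admissible.
Apply Theorem~\ref{thm:box} and use $600\sqrt2<850$.
\end{proof}

\subsection{From colors to odd functions}
\begin{lemma}\label{lem:functions}
Let $n\ge r$. A proper coloring of $G_{n,r}$ with colors in $[q]$ gives odd
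$1$-Lipschitz functions $f_1,\ldots,f_q$ on $\{\pm1\}^n$ such that
$\max_i|f_i(x)|\ge r/2$ for all $x$. If the neighbors of each vertex carry at
most $t$ colors, then at most $2t$ of these functions are nonzero at each $x$.
\end{lemma}
\begin{proof}
Take $[n]\times\{\pm1\}$ as the ground set, and put
$A(x)=\{(j,x_j):j\in[n]\}$. Then $|A(x)\cap A(x')|=\dist(-x,x')$ in the
Hamming metric. Let $\I_i$ be the set of $x$ for which $A(x)$ has color $i$.
Define
\begin{equation}\label{eq:bump}
 a_i(x)=\max\{0,\,r-\dist(x,\I_i)\},\qquad
 f_i(x)=\tfrac12\bigl(a_i(x)-a_i(-x)\bigr),
\end{equation}
with $a_i=0$ when $\I_i$ is empty. Each $f_i$ is odd and $1$-Lipschitz.

If $a_i(-x)>0$, then some $x'\in\I_i$ has $|A(x)\cap A(x')|<r\le n$.
So $A(x)$ has a neighbor of color $i$. For $x\in\I_i$ this is impossible,
and therefore $f_i(x)=r/2$. In general, $f_i(x)\ne0$ requires color $i$ to
occur among the neighbors of $A(x)$ or of $A(-x)$.
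\end{proof}

\begin{proposition}\label{prop:neighbors}
Let $n\ge r$. If the neighbors of each vertex carry at most $t$ colors in a
proper coloring of $G_{n,r}$, then $r<2500\sqrt t$.
\end{proposition}
\begin{proof}
Lemma~\ref{lem:functions} and Theorem~\ref{thm:sparse} give
$r/2\le850\sqrt{2t}$.
\end{proof}

Taking $t=\psi(G_{n,r})-1$ proves Theorem~\ref{thm:local}.

\subsection{Partitions of the lattice}
\begin{proof}[Proof of Theorem~\ref{thm:lebesgue}]
Let $t$ be the largest number of parts met by a ball of radius $r$, and
suppose that $2t<N$. Put $d=2t$ and regard $\Z^{d+1}$ as a coordinate
sublattice of $\Z^N$. Choose an integer $L>\Delta+r$, where $\Delta$ bounds
the $\ell_1$ diameters of the parts. For the finitely many parts $\I_i$
meeting $\Sigma_{d,L}$, define $f_i$ by \eqref{eq:bump} in the $\ell_1$
metric. These functions form an admissible map. If
$x\in\I_i\cap\Sigma_{d,L}$, then $\dist(-x,\I_i)\ge2L-\Delta>r$, so
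$f_i(x)=r/2$. Theorem~\ref{thm:box} gives
$r\le1200\sqrt{2t}<1700\sqrt t$.
\end{proof}

\section{Families without sparsity}\label{sec:many}

Subtracting a moving threshold makes any family sparse.
For $a\ge0$ put
\[
                 \shr_a(u)=\sgn(u)\max\{0,|u|-a\}.
\]
This function is odd in $u$, and is $1$-Lipschitz in each of $a$ and $u$.
We also use the fact that the $k$th largest of several $1$-Lipschitz
functions is $1$-Lipschitz.

\begin{corollary}[A near tie]\label{cor:tie}
Let $f_1,\ldots,f_q$ be odd and $1$-Lipschitz on $\{\pm1\}^m$, and let
$1\le t<q$. At some vertex, the $t+1$ largest of the numbers $|f_i(x)|$
differ by at most $1700\sqrt t$.
\end{corollary}
\begin{proof}
Let $\vartheta(x)$ be the $(t+1)$st largest of these numbers. Apply
Theorem~\ref{thm:sparse} to the functions $\frac12\shr_{\vartheta(x)}(f_i(x))$.
\end{proof}

To prove Theorem~\ref{thm:many}, we shift the functions so that no near tie
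occurs at a high level. Exponential shifts are used in a similar way for
graph decompositions by Miller, Peng, and Xu \cite{MPX}.

\begin{proof}[Proof of Theorem~\ref{thm:many}]
Put $t=16m$ and $\eta=1700\sqrt t=6800\sqrt m$. If $q\le t$,
Theorem~\ref{thm:sparse} applies directly. Assume that $q>t$, and put
$h=\eta\log_2(8q/t)$.

\step{Step 1 (choosing the shifts).}
Let $\xi_1,\ldots,\xi_q$ be independent, with
$\Prob(\xi_i>u)=2^{-u/\eta}$ for $u\ge0$. The expected number exceeding $h$
is $t/8$. With probability at least $1/2$, fewer than $t/4$ exceed $h$.

Fix $x$. Call $|f_i(x)|+\xi_i$ the score of $i$, and let $\vartheta^*(x)$ be
the $(t+1)$st largest score. Condition on the set of indices of the $t$
largest scores and on all the other scores. The top $t$ scores are then
independent, each conditioned to exceed $\vartheta^*(x)$. By lack of memory,
each exceeds $\vartheta^*(x)+\eta$ with probability at least $1/2$.
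By Hoeffding's inequality, at least $t/4$ of them do so, except with
probability at most $e^{-t/8}=e^{-2m}$.

Since $2^me^{-2m}<1/2$, we can fix the shifts so that every $x$ has an index
$i$ with
\begin{equation}\label{eq:leader}
          \xi_i\le h,\qquad |f_i(x)|+\xi_i>\vartheta^*(x)+\eta .
\end{equation}

\step{Step 2 (the sparse family).}
Put $\xi_i'=\min\{\xi_i,h\}$. Let $\vartheta(x)$ be the maximum of $h$ and the
$(t+1)$st largest of the numbers $|f_i(x)|+\xi_i'$. The functions
\[
                 x\longmapsto\tfrac12\shr_{\vartheta(x)-\xi_i'}(f_i(x))
\]
are odd and $1$-Lipschitz, and at most $t$ are nonzero at each vertex.
Theorem~\ref{thm:sparse} gives $x$ with
$|f_i(x)|+\xi_i'\le\vartheta(x)+\eta$ for all $i$.
If $\vartheta(x)>h$, then $\vartheta(x)\le\vartheta^*(x)$, which contradicts
\eqref{eq:leader}. Hence $\vartheta(x)=h$, and
$\max_i|f_i(x)|\le h+\eta=\eta\log_2(q/m)$.

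\step{Step 3 (colorings).}
Apply the first assertion to the functions of Lemma~\ref{lem:functions},
with $q=\max\{n,\chi(G_{n,r})\}$. It gives $r\le13600\sqrt n\log_2(2q/n)$.
If $r>13600\sqrt n$, then $q>n$. Thus $q=\chi(G_{n,r})$, and the stated bound
follows.
\end{proof}

\section{The Dirac matrices and their topological class}\label{sec:topology}

Fix an even $d\ge2$ and an admissible map $F:\Sigma_{d,L}\to\R^q$.
By appending a zero coordinate, we may assume that $q$ is even.
Let $X=\{-L,\ldots,L\}^{d+1}$, and set $F=0$ on $X\setminus\Sigma$.
Let $S$ be the boundary of the solid box $[-L,L]^{d+1}$. It is a
$d$-sphere with the antipodal involution. The \emph{cell} of a point
$z\in S$ is
\[
       \sigma(z)=\prod_{j=1}^{d+1}\{\lfloor z_j\rfloor,\lceil z_j\rceil\}.
\]
Some coordinate of $z$ equals $\pm L$. Hence $\sigma(z)\subseteq\Sigma$, and
at most $d$ coordinates of $z$ are nonintegral.

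\subsection{The matrices}
\paragraph{The potential.}
Put
\begin{equation}\label{eq:b}
  R=1000,\qquad b=16\lceil18\sqrt d\,\rceil,\qquad\text{so that}\quad
  288\sqrt d\le b\le300\sqrt d .
\end{equation}
Let $\theta:\R\to\R$ be the continuous odd nondecreasing function with
\[
  \theta(u)=\frac{Ru}{b\,(b+1-u)}\quad(0\le u\le b),\qquad
  \theta(u)=R\quad(u\ge b).
\]
We shall use the inequalities
\begin{equation}\label{eq:theta}
  2\theta(u)\ge\frac{500}{b+1-u}\quad(b/4\le u\le b),\qquad
  \theta'(u)\le\frac{2R}{(b+1-|u|)^2}\quad(|u|<b).
\end{equation}
In particular $\theta$ is $2R$-Lipschitz.

\paragraph{Clifford generators.}
Let $W=\C^{d+1}\oplus\C^{q/2}$, and identify the second summand with $\R^q$.
For $v\in W$, let $\gamma(v)$ be the sum of exterior multiplication by $v$
on $\bigwedge W$ and its adjoint. It is Hermitian, is real-linear in $v$,
exchanges even and odd forms, and satisfies $\gamma(v)^2=\|v\|^2$.
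Hence $\gamma(v)$ and $\gamma(v')$ anticommute when $v,v'$ are orthogonal
for the real inner product. Let $e_1,\ldots,e_{d+1}$ be the standard basis of
$\C^{d+1}$. Let $\Gamma_1,\ldots,\Gamma_q$ be the images under $\gamma$ of
the standard basis of $\R^q$.

\paragraph{The family.}
For $u\in[-L,L]$, let $\nu(u)\in\C^{\{-L,\ldots,L\}}$ be the unit vector
whose $k$th entry is $\sqrt{\max\{0,1-|u-k|\}}$. The space $\C^X$ is a tensor
product of $d+1$ copies of $\C^{\{-L,\ldots,L\}}$. Given $z\in S$, let $P_j$
be the orthogonal projection onto $\nu(z_j)$ in the $j$th factor.
These projections commute and depend continuously on $z$.

Let $\mathbb D$ be the open unit disc in $\C$. For $z\in S$,
$w\in\overline{\mathbb D}^{\,d+1}$, and $y\in\R^q$, define operators on
$\C^X\otimes\bigwedge W$ by
\begin{equation}\label{eq:H}
\begin{gathered}
 D_j=P_j\otimes\gamma(w_je_j)+(1-P_j)\otimes\gamma(e_j),\qquad
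 V=\sqrt d\,\sum_{i=1}^q\theta(y_i-F_i)\otimes\Gamma_i,\\
 H_F(z,w,y)=\sum_{j=1}^{d+1}D_j+V .
\end{gathered}
\end{equation}
Here $\theta(y_i-F_i)$ is multiplication by the function
$x\mapsto\theta(y_i-F_i(x))$. All these operators are Hermitian and exchange
even and odd forms. Moreover
\begin{equation}\label{eq:relations}
   D_j^2=|w_j|^2P_j+(1-P_j),\qquad D_jD_l=-D_lD_j\quad(j\ne l).
\end{equation}

The following proposition contains all the analysis. It is proved in
Section~\ref{sec:kernel}.

\begin{proposition}[Kernel vectors]\label{prop:kernel}
Let $F$ be admissible, and suppose that $H_F(z,w,y)$ is not invertible.
Then
\begin{enumerate}[(a)]
\item some $x\in\sigma(z)$ satisfies $\|y-F(x)\|_\infty\le b$;
\item $|w_j|<1$ for every $j$.
\end{enumerate}
\end{proposition}

\subsection{Four facts from \texorpdfstring{$K$}{K}-theory}
Let $B$ be a locally compact Hausdorff space with an involution $\tau$.
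Consider an equivariant map $h:E^0\to E^1$ of complex $\Z_2$-vector bundles
over $B$. Its \emph{singular set} consists of the points where it is not
invertible. If this set is compact, $h$ defines a class $[h]$ in the
compactly supported group $K_{\Z_2}(B)$. This group is a module over the
representation ring $\Z[\epsilon]/(\epsilon^2-1)$, where $\epsilon$ is the
sign representation. The first three facts below are standard consequences
of the description by complexes and the Thom isomorphism in
\cite[Section~3]{Segal}.

\begin{enumerate}[(K1)]
\item The class is additive under direct sums, and is zero if the singular
set is empty. It is unchanged by a homotopy whose singular set in
$B\times[0,1]$ is compact.
\item Let $g:B\to\C^s$ be continuous, with $g\circ\tau=-g$. If $g$ has no
zero on the singular set of $h$, then $(1-\epsilon)^s[h]=0$.
Indeed, tensor $h$ with the Koszul complex of $\lambda g$, for
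$0\le\lambda\le1$. The result is always exact off the singular set of $h$.
It represents $(1-\epsilon)^s[h]$ at $\lambda=0$ and is everywhere exact
at $\lambda=1$.
\item Let $S$ be a compact $\Z_2$-space and $W$ a unitary representation.
The map $\gamma(v):\bigwedge^{\rm even}W\to\bigwedge^{\rm odd}W$ over
$(z,v)\in S\times W$ defines the \emph{Thom class}. It freely generates
$K_{\Z_2}(S\times W)$ as a module over $K_{\Z_2}(S)$.
\item For the antipodal action, $K_{\Z_2}(S^{2s})=K(\R P^{2s})$, and in this
group $1-\epsilon$ has order exactly $2^s$ \cite[Theorem~7.3]{Adams}.
Therefore $(1-\epsilon)^s=2^{s-1}(1-\epsilon)\ne0$.
\end{enumerate}

\subsection{The class of the family}
Let $B=S\times\mathbb D^{d+1}\times\R^q$, with
$\tau(z,w,y)=(-z,w,-y)$. Let $\tau$ act on $W$ by $(w,y)\mapsto(w,-y)$,
and hence on $\bigwedge W$. Let it act on $\C^X$ through $x\mapsto-x$.
Conjugation by $\tau$ replaces $z$ by $-z$ in $P_j$, fixes
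$\gamma(w_je_j)$ and $\gamma(e_j)$, and negates $\Gamma_i$.
Since $F$ and $\theta$ are odd,
\[
                 \tau H_F(z,w,y)\tau^{-1}=H_F(-z,w,-y).
\]
Thus the even-to-odd part $h_F$ of $H_F$ is an equivariant bundle map over
$B$. It is singular exactly where $H_F$ is. A radial homeomorphism
$\mathbb D\to\C$ identifies $B$ with $S\times W$.

\begin{lemma}\label{lem:thom}
The singular set of $h_F$ is compact, and $[h_F]$ is the Thom class.
\end{lemma}
\begin{proof}
The maps $\lambda F$, $0\le\lambda\le1$, are all admissible. The set of
$(z,w,y,\lambda)$ at which $H_{\lambda F}$ is singular is closed in
$S\times\overline{\mathbb D}^{\,d+1}\times\R^q\times[0,1]$.
It is bounded by Proposition~\ref{prop:kernel}(a), and lies in
$B\times[0,1]$ by part~(b). So it is a compact subset of $B\times[0,1]$,
and (K1) gives $[h_F]=[h_0]$.

For $F=0$, the projections $P_j$ commute with $H_0$, and
\[
   H_0^2=\sum_j\bigl(|w_j|^2P_j+1-P_j\bigr)+d\sum_i\theta(y_i)^2 .
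\]
The common range of the $P_j$ in $\C^X$ is the line spanned by
$\bigotimes_j\nu(z_j)$. This vector is a continuous equivariant section, so
these lines form an equivariantly trivial bundle. On its orthogonal
complement $H_0^2\ge1$, and that summand contributes zero.

On the line bundle, $H_0$ is $\gamma$ of the vector
$(w,\sqrt d\,\theta(y_1),\ldots,\sqrt d\,\theta(y_q))$. Each coordinate of
this vector is a positive multiple of the corresponding coordinate of the
point of $W$. A straight-line homotopy to the map in (K3) is therefore
singular only on $S\times\{0\}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:box}}
Put $s=d/2$. Define $g:B\to\R^d=\C^s$ by
\[
        g(z,w,y)=\sum_{i=1}^q\shr_b(y_i)\,(1,i,i^2,\ldots,i^{d-1}).
\]
Then $g\circ\tau=-g$. By Lemma~\ref{lem:thom}, (K3), and (K4), the class
$(1-\epsilon)^s[h_F]$ is nonzero. So (K2) supplies a singular point $(z,w,y)$
at which $g$ vanishes.

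Proposition~\ref{prop:kernel}(a) gives $x\in\Sigma$ with
$\|y-F(x)\|_\infty\le b$. Whenever $F_i(x)=0$, we have $|y_i|\le b$ and
$\shr_b(y_i)=0$. Thus at most $d$ terms in the sum defining $g$ are nonzero.
Any $d$ or fewer of the vectors $(1,i,\ldots,i^{d-1})$ are linearly
independent, so every term is zero. Hence $\|y\|_\infty\le b$, and
$\|F(x)\|_\infty\le2b\le600\sqrt d$.\qed

\section{The kernel estimates}\label{sec:kernel}

We prove Proposition~\ref{prop:kernel}. Write $H=H_F(z,w,y)$ and
$\sigma=\sigma(z)$, and let $\Phi$ be a unit vector with $H\Phi=0$.
Since $H$ is Hermitian, every operator $A$ satisfies
\begin{equation}\label{eq:test}
                     \langle\Phi,(HA+AH)\Phi\rangle=0 .
\end{equation}
We use one choice of $A$ for each function and level, and then one choice for
each coordinate direction.

\subsection{A distribution on the cell}
\begin{lemma}\label{lem:cell}
The vector $\Phi$ lies in $\C^\sigma\otimes\bigwedge W$.
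\end{lemma}
\begin{proof}
Fix $j$. The coordinate projection onto the points with
$x_j\notin\{\lfloor z_j\rfloor,\lceil z_j\rceil\}$ commutes with every term
of $H$. On its range $P_j=0$, so $D_j=1\otimes\gamma(e_j)$. This operator
anticommutes with all other terms of $H$. Thus $H^2=1+(H-D_j)^2$ there, and
the projection of $\Phi$ is zero.
\end{proof}

From now on, restrict all operators to the invariant subspace
$\C^\sigma\otimes\bigwedge W$. Probabilities and expectations refer to the
distribution giving $x\in\sigma$ the mass $\|\Phi(x)\|^2$. Put
\[
             U_i(x)=y_i-F_i(x),\qquad T_i(a)=\Prob(|U_i|>a).
\]
Each $U_i$ changes by at most one between adjacent points of $\sigma$.

\subsection{One function at a time}
\begin{lemma}[The tail recurrence]\label{lem:recurrence}
For every $i$ and every $a\ge1$,
\[
                 T_i(a-1)\ge\bigl(1+2\theta(a)\bigr)\,T_i(a+1).
\]
\end{lemma}
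\begin{proof}
Let $D$ be the sum of the $D_j$ for which $z_j$ is not an integer.
There are at most $d$ such terms, so \eqref{eq:relations} gives
$\|D\|\le\sqrt d$. For the other indices, $P_j=1$ on the cell, and $D_j$ acts
only on $\bigwedge W$.

Let $\Pi$, $\Pi_+$, and $\Pi_-$ be the coordinate projections onto the sets
\[
        \{U_i>a\},\qquad\{a<U_i\le a+1\},\qquad\{a-1<U_i\le a\},
\]
respectively. Take $A=\Gamma_i\Pi$. The generator $\Gamma_i$ anticommutes
with every $D_j$ and every other $\Gamma_l$, and $\Pi$ commutes with all
multiplication operators. Hence
\[
        HA+AH=2\sqrt d\,\theta(U_i)\Pi+\Gamma_i(\Pi D-D\Pi).
\]
The matrix $D$ links only equal or adjacent points. Therefore
$\Pi D-D\Pi=\Pi_+D\Pi_--\Pi_-D\Pi_+$. After division by $\sqrt d$,
identity \eqref{eq:test} gives
\[
   2\,\E\bigl[\theta(U_i)\mathbf 1_{U_i>a}\bigr]
   \le2\|\Pi_+\Phi\|\,\|\Pi_-\Phi\|
   \le\Prob(a-1<U_i\le a+1).
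\]
Since $\theta$ is odd, the same argument applies to $-U_i$. Adding the two
inequalities gives $2\theta(a)T_i(a)\le T_i(a-1)-T_i(a+1)$.
Finally, $T_i(a)\ge T_i(a+1)$.
\end{proof}

\subsection{Summing over the functions}
The recurrence bounds a tail by the mass of an inner band. We may choose a
band on which $F_i$ does not vanish. This is the step that eliminates $q$.

\begin{lemma}[The total tail]\label{lem:tails}
One has $\sum_iT_i(b/2)\le d$. For every even integer $h$ with
$b/2\le h\le b$,
\begin{equation}\label{eq:tails}
                 \sum_iT_i(h)\le\frac{32\,d\,(b+1-h)^5}{b^5}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $i$. At least one of the disjoint intervals $(b/4,3b/8]$ and
$(3b/8,b/2]$ does not contain $|y_i|$. Call it $(\alpha,\beta]$. Apply
Lemma~\ref{lem:recurrence} at the $b/16$ levels
$a=\alpha+1,\alpha+3,\ldots,\beta-1$. By \eqref{eq:theta},
\[
       T_i(\alpha)\ge(1+500/b)^{b/16}\,T_i(\beta)\ge2T_i(\beta).
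\]
If $F_i(x)=0$, then $|U_i(x)|=|y_i|\notin(\alpha,\beta]$. Consequently
\[
   T_i(b/2)\le T_i(\beta)\le T_i(\alpha)-T_i(\beta)\le\Prob(F_i\ne0).
\]
By sparsity, the probabilities on the right sum to at most $d$.

Now let $h$ be even with $b/2\le h\le b-2$, and put $\ell=b-1-h\ge1$.
Convexity gives $(1+2u)^5\le1+242u$ for $0\le u\le1$. Hence
\[
   1+2\theta(h+1)\ge1+\frac{500}{\ell+1}\ge1+\frac{250}{\ell}
        \ge\Bigl(\frac{\ell+2}{\ell}\Bigr)^5 .
\]
By Lemma~\ref{lem:recurrence}, the ratio $T_i(h)/(b+1-h)^5$ is therefore
nonincreasing along the even integers from $b/2$ to $b$. Its first value is
at most $32T_i(b/2)/b^5$. Summing over $i$ proves \eqref{eq:tails}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}(a)]
By \eqref{eq:tails} and \eqref{eq:b}, $\sum_iT_i(b)\le32d/b^5<1$.
So with positive probability $|U_i(x)|\le b$ for every $i$.
\end{proof}

\subsection{One direction at a time}
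Fix $j$. For $x\in\sigma$, let $x^j$ be its neighbor in $\sigma$ in direction
$j$; if $z_j$ is an integer, put $x^j=x$. Define
\[
                 \delta_i(x)=\theta(U_i(x))-\theta(U_i(x^j)).
\]

\begin{lemma}[A step changes the potential little]\label{lem:step}
One has $\E\sum_i\delta_i^2<4/d$.
\end{lemma}
\begin{proof}
We split the sum according to the size of $|U_i(x)|$.

\step{Step 1 (terms with $|U_i(x)|\le b/2$).}
Between $U_i(x)$ and $U_i(x^j)$, every number has absolute value at most
$b/2+1$. So \eqref{eq:theta} gives $|\delta_i(x)|\le8R/b^2$.
Also $\delta_i(x)=0$ unless $F_i(x)\ne0$ or $F_i(x^j)\ne0$, which leaves at
most $2d$ indices. These terms contribute at most $128R^2d/b^4$.

\step{Step 2 (terms with $|U_i(x)|>b/2$).}
Let $h=h_i(x)$ be the largest even integer with $h\le b-2$ and
$h<|U_i(x)|$. Then $h\ge b/2$. We claim that
\[
       \delta_i(x)^2\le324R^2\omega(h),\qquad\text{where }\
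       \omega(h)=(b+1-h)^{-4}.
\]
For $h=b-2$ this says $|\delta_i(x)|\le2R$, which always holds.
For $h\le b-4$, every $u$ between $U_i(x)$ and $U_i(x^j)$ has
$|u|\le h+3$. Then $b+1-|u|\ge(b+1-h)/3$, and \eqref{eq:theta} proves the
claim.

For even $h$ between $b/2$ and $b-2$, the event $h_i\ge h$ is the event
$|U_i|>h$. Moreover $\omega(h)-\omega(h-2)\le8(b+1-h)^{-5}$.
Summation by parts and Lemma~\ref{lem:tails} give
\begin{align*}
 \sum_i\E\bigl[\omega(h_i)\mathbf 1_{|U_i|>b/2}\bigr]
 &=\omega(b/2)\sum_iT_i(b/2)
   +\sum_{\substack{b/2<h\le b-2\\ h\text{ even}}}
        \bigl(\omega(h)-\omega(h-2)\bigr)\sum_iT_i(h)\\
 &\le\frac{16d}{b^4}+\frac b4\cdot\frac{256d}{b^5}=\frac{80d}{b^4}.
\end{align*}

\step{Step 3 (the total).}
Since $128+324\cdot80=26048$, $R=1000$, and $b\ge288\sqrt d$,
\[
   \E\sum_i\delta_i^2\le\frac{26048\,R^2d}{b^4}
      \le\frac{26048\cdot10^6}{288^4\,d}<\frac4d .\qedhere
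\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}(b)]
Suppose that $|w_j|=1$. Then $D_j^2=1$ by \eqref{eq:relations}.
Regard $V$ as a function of $x$ with values in the operators on
$\bigwedge W$, and write
\[
   V=V_++V_-,\qquad V_\pm(x)=\tfrac12\bigl(V(x)\pm V(x^j)\bigr).
\]
The function $V_+$ does not depend on $x_j$. It therefore commutes with $P_j$
and anticommutes with $D_j$. The other terms $D_l$ also anticommute with
$D_j$. Taking $A=D_j$ in \eqref{eq:test} gives
\[
                 0=2+2\operatorname{Re}\langle D_j\Phi,V_-\Phi\rangle .
\]
As $\|D_j\Phi\|=1$, it follows that $\|V_-\Phi\|\ge1$. But
$V_-=\frac12\sqrt d\sum_i\delta_i\Gamma_i$, so Lemma~\ref{lem:step} gives
\[
                 \|V_-\Phi\|^2=\frac d4\,\E\sum_i\delta_i^2<1 .
\]
This contradiction completes the proof.
\end{proof}

\end{document}
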